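\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,upgreek,booktabs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\cN}{\mathcal N}
\newcommand{\law}{\operatorname{law}}
\newcommand{\D}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ngl}{\mathsf{neg}}
\newcommand{\ok}{\mathsf{ok}}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ot}{\widetilde O}

\title{Full Ballistic Acceleration for High-Accuracy\\ Log-Concave Sampling from a Cold Start}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Altschuler, Chewi, and Zhang showed that a log-concave distribution on $\R^d$ with condition number $\kappa$ can be sampled to KL error $\eps^2$ with $\Ot(\kappa^{5/6}d^{5/3}/\eps^{2/3})$ gradient evaluations, and they asked whether the exponent of $\kappa$ can be lowered to $1/2$. We give an algorithm that uses $O(\kappa^{1/2}d^{1/4}\log^{3/2}(2\kappa d/\eps))$ gradient evaluations on every run. It needs no warm start and no smoothness beyond bounds on the Hessian. Published high-accuracy samplers attain this rate only from a warm start.

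The proof has two parts. The first is a discrete-time hypocoercivity theorem in relative entropy, which follows from the symmetrized Talagrand inequality. The second is a randomized momentum update which is, on average, a convex combination of gradients, and which essentially never increases relative entropy, even far from equilibrium.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the problem of sampling from $\pi\propto e^{-V}$ on $\R^d$ with queries to $\nabla V$, where $0\prec\alpha I\preceq\nabla^2V\preceq\beta I$ and $\kappa:=\beta/\alpha$. Nesterov's method \cite{Nes83} minimizes such a $V$ with $O(\sqrt\kappa\log(1/\eps))$ queries. This guarantee has three features: the dependence on $\kappa$ is ballistic, the dependence on the accuracy is logarithmic, and no special initialization is required. We seek a sampler with all three.

\paragraph{Progress on acceleration.}
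The first bound sublinear in $\kappa$ is due to \cite{ACZ25}. Since then, Lu \cite{Lu26} has proved that the underdamped Langevin diffusion contracts relative entropy at the ballistic rate, and several high-accuracy samplers have appeared (Table~\ref{tab}). Those with $\sqrt\kappa$ dependence either assume a warm start or pay a superlinear power of $d$. When the warm start is generated algorithmically, the published bounds lose the exponent $1/2$.

\begin{table}[h]
\centering
\begin{tabular}{lll}
\toprule
Reference & Start & Queries, up to polylogarithmic factors\\
\midrule
\cite{ACZ25} & cold & $\kappa^{5/6}d^{5/3}\eps^{-2/3}$\\
\cite{ACZ25} with \cite{Lu26} & cold & $\kappa^{5/6}d^{1/3}\eps^{-2/3}$\\
\cite{LL26} & cold & $\kappa^{1/2}d^{2}$\\
\cite{CCRZ26} & cold & $\kappa^{2/3}d^{1/3}$\\
\cite{YGC26} & cold & $\kappa^{6/7}d^{1/4}$\\
\cite{CCLZ26a,YGC26} & warm & $\kappa^{1/2}d^{1/4}$\\
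Theorem~\ref{thm:main} & cold & $\kappa^{1/2}d^{1/4}$\\
\bottomrule
\end{tabular}
\caption{Bounds sublinear in $\kappa$ under Hessian bounds alone. The error metrics vary between works, and several of the earlier bounds hold in expectation.}\label{tab}
\end{table}

\subsection{Contribution}

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]
From a Gaussian initialization at an approximate minimizer of $V$, one can produce a sample whose law is within $\eps^2$ of $\pi$ in KL divergence using at most $O(\kappa^{1/2}d^{1/4}\log^{3/2}(2\kappa d/\eps))$ gradient evaluations.
\end{theorem}

Up to logarithmic factors, this improves every cold-start bound in Table~\ref{tab} for all values of the parameters. The exponent of $\kappa$ is optimal in high dimension, already for Gaussian targets \cite{Che+24}. The result extends to the setting of the formal acceleration theorem of \cite{ACZ25}, namely convex potentials with a Poincar\'e inequality, and to log-concave targets with no isoperimetric assumption (Corollary~\ref{cor}).

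\paragraph{What remains open.}
One would most like a cold-start bound of the form $\sqrt\kappa\,d^{o(1)}\operatorname{polylog}(1/\eps)$. We do not prove this. Our momentum update requires the gradient to vary by less than one, in Euclidean norm and in the units of one step, and this forces the exponent $1/4$. For bounded $\kappa$ and moderate accuracy, the subpolynomial bounds of \cite{OAI26,ZW26} are better than ours. When $\kappa$ exceeds a large power of $d$, methods with $\operatorname{poly}(d,\log\kappa)$ complexity are better; see \cite[Footnote 1]{CCRZ26}.

\subsection{Techniques}

\paragraph{Starting point.}
As in \cite{CCLZ26a,YGC26}, the state is a pair $(X,Y)$ with $Y-X$ standard Gaussian at equilibrium. We alternate between reflecting $Y$ through $X$ and approximately reflecting $X$ through $Y$. This is a randomized Verlet scheme. The existing convergence analyses are in $L^2$, which loses a factor of order $d$ from a cold start.

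\paragraph{Entropy decay.}
In \S\ref{sec:decay} we bound the second difference in time of the squared Wasserstein distance to equilibrium. This is a discrete counterpart of the Wasserstein corrector of \cite{Lu26}. We compare $W_2^2$ with an entropic transport cost, using Fathi's inequality \cite{Fat18} in one direction and data processing in the other. The argument asks two things of the dynamics: it must not increase relative entropy, and its force must obey a one-sided convexity inequality. The second property holds when the force is a convex combination of gradients at suitably distributed points.

\paragraph{A convex kick that does not create entropy.}
The two requirements are in tension. A sampled gradient is a convex combination, but its noise creates entropy. A bounce creates no entropy, but it can put a large negative weight on a reference gradient. In \S\ref{sec:kick} we hide the noise in a Gaussian component of the momentum, using exponentially distributed jumps with bounded rates. This is exact when the momentum is typical, which need not be the case from a cold start. We therefore split off a second Gaussian component and use it as a probe. When the probe shows that the momentum is strongly aligned with a sampled gradient difference, we instead bias the weights in the direction that dissipates energy.

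\subsection{Related work}

\paragraph{Acceleration.}
The reflected chain and the half-turn come from \cite{CCLZ26a,YGC26}, which build on the proximal sampler \cite{LST21,CCSW22}. Entropic acceleration for randomized Hamiltonian Monte Carlo, and an obstruction for the bouncy particle sampler, are proved in \cite{MW26}. Bou-Rabee \cite{BR26} obtains $\sqrt\kappa$ dependence from a cold start under the additional assumption of a Lipschitz Hessian.

\paragraph{Dimension dependence.}
Hamiltonian dynamics for a Gaussian-smoothed potential is used in \cite{CCLZ26b,CCLZ26c} to reach the exponents $d^{1/6}$ at low accuracy and $d^{1/5}$ at high accuracy. Subpolynomial dependence on $d$ is obtained in \cite{OAI26,ZW26}. To our knowledge, none of these works gives $\sqrt\kappa$ dependence from a cold start. Gaussian smoothing and the absorption of estimation noise into a Gaussian are themes of this line of work, and we use both. Our local sampler is the first-order rejection sampler of \cite{CCDR26}.

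\section{Preliminaries}

We write $\gamma$ for the standard Gaussian law and its density, $h$ for differential entropy, $I$ for mutual information, and $\mathsf R_2:=\log(1+\chi^2)$. The symbol $\uppi$ is the number $3.14\ldots$. We use the Gibbs variational inequality and the weak triangle inequality \cite[\S2]{ACZ25}:
\begin{align}
\E_\nu\phi&\le \KL(\nu\|\mu)+\log\E_\mu e^\phi,\label{gibbs}\\
\KL(\nu\|\pi)&\le 2\KL(\nu\|\mu)+\mathsf R_2(\mu\|\pi).\label{triangle}
\end{align}

The following facts about an $\alpha$-strongly log-concave law $\mu$ are standard \cite{BGL14}. It satisfies Talagrand's inequality $W_2^2(\cdot,\mu)\le\frac2\alpha\KL(\cdot\|\mu)$. The distance to its mode has second moment at most $d/\alpha$, and exceeds $(\sqrt d+s)/\sqrt\alpha$ with probability at most $e^{-s^2/2}$. The convolution $\mu*\cN(0,tI)$ is $(\alpha^{-1}+t)^{-1}$-strongly log-concave, and its potential is $1/t$-smooth.

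If $V$ is $\beta$-smooth, then integrating the exponential of $-V(x-v)\ge -V(x)+\ip{\nabla V(x)}v-\frac\beta2|v|^2$ gives
\begin{equation}\label{subg}
\E_\pi e^{\ip{\nabla V}v}\le e^{\beta|v|^2/2}\qquad\text{for all }v\in\R^d.
\end{equation}

\begin{theorem}[Symmetrized Talagrand inequality \cite{Fat18}]\label{thm:fathi}
If $\mu,\nu$ have means $a,b$, then
\[
\tfrac12W_2^2(\mu,\nu)\le\KL(\mu\|\gamma)+\KL(\nu\|\gamma)-\ip ab .
\]
\end{theorem}
Fathi states this for centered $\mu$. The form above follows by centering both measures.

\paragraph{Smoothed potentials.}
For $t>0$, let $e^{-V_t}:=\pi*\cN(0,tI)$ and
\[
\pi^t_y(\D z)\propto \exp\bigl(-V(z)-|z-y|^2/(2t)\bigr)\,\D z .
\]
Then $\nabla V_t(y)=\E_{\pi^t_y}\nabla V=(y-\E_{\pi^t_y}Z)/t$. For convex $V$, the law $\pi^t_y$ is $1/t$-strongly log-concave, and its mode is within $t|\nabla V(y)|$ of $y$.

\paragraph{Parameters.}
For $\eps\in(0,1]$, set
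\begin{equation}\label{param}
M:=\frac{2\kappa d}\eps,\quad L:=\lceil C_1\log M\rceil,\quad R:=\sqrt{dL},\quad \eta:=\frac{c_0}{L\sqrt d},\quad \delta:=C_0\eta R=\frac{C_0c_0}{\sqrt L}.
\end{equation}
The universal constants are chosen in the following order: $C_0$ large, then $c_0$ small, then $C_1$ large. A quantity is \emph{negligible}, written $\ngl$, if it is at most $(ML)^Ce^{-cL}$ for constants $c,C>0$ that do not depend on $C_1$. By taking $C_1$ large, we can make any negligible quantity smaller than any fixed power of $1/M$.

\section{Ballistic entropy decay for reflected chains}\label{sec:decay}

\subsection{Main result}

Let $\mu$ be a probability density with finite second moment. Set $e^{-U}:=\mu*\gamma$ and $\bpi(x,y):=\mu(x)\gamma(y-x)$. A \emph{reflected chain} is a sequence of square-integrable pairs $(X_n,Y_n)_{0\le n\le n_0}$ such that $Y_0-X_0\sim\gamma$ is independent of $X_0$ and
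\[
Y_{n+1}=2X_{n+1}-Y_n .
\]
Put $Y_{-1}:=2X_0-Y_0$, which has the same law as $Y_0$. The \emph{force} is $f_n:=Y_n-\frac12(X_n+X_{n+1})$, so that $Y_{n+1}-2Y_n+Y_{n-1}=-4f_n$. Define
\[
H_n:=\KL(\law(X_n,Y_n)\|\bpi),\qquad a_n:=\KL(\law X_n\|\mu),\qquad b_n:=\KL(\law Y_n\|e^{-U}).
\]
Let $u_n$ be the function of $Y_n$ for which $Y_n\mapsto Y_n+u_n$ is the optimal transport map to $e^{-U}$.

\begin{theorem}[Entropy decay]\label{thm:decay}
Suppose that $H_0<\infty$ and that, for some $\iota\ge0$ and all $0\le n<n_0$:
\begin{enumerate}[label=(C\arabic*)]
\item (no entropy creation) $H_{n+1}\le H_n+\iota$;
\item (convex force) $\E\ip{f_n}{u_n}\le\E[U(Y_n+u_n)-U(Y_n)]+(H_n-b_n)+\iota$.
\end{enumerate}
Then
\[
\frac1{n_0+1}\sum_{n=0}^{n_0}\frac{a_n+b_n}2\le\frac{11}{12}\,H_0+\frac{W_2^2(\law X_0,\mu)}{48\,n_0^2}+(n_0+1)\,\iota .
\]
\end{theorem}

The factor $n_0^{-2}$ is the source of the acceleration. We will verify (C2) with the following lemma.

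\begin{lemma}[One-sided bound for gradients]\label{lem:PL}
If $V$ is convex and $\eta$-smooth and $\eta t\le1$, then for all $y,u\in\R^d$,
\[
\log\E_{\pi^t_y}e^{\ip{\nabla V}u}\le V_t(y+u)-V_t(y).
\]
\end{lemma}

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $W_n:=\frac12W_2^2(\law Y_n,e^{-U})$ and $k_n:=H_n-a_n$. For a pair $(X,Y')$, write
\begin{equation}\label{cost}
K(Y'|X):=\E\,\KL\bigl(\law(Y'\mid X)\,\|\,\cN(X,I)\bigr)=\tfrac12\E|Y'-X|^2-h(Y')+I(Y';X)+\tfrac d2\log2\uppi .
\end{equation}
By the chain rule and reflection symmetry, $k_n=K(Y_n|X_n)=K(Y_{n-1}|X_n)$. Let $S_n$ be the infimum of $K(Y'|X_n)$ over all couplings of $X_n$ with $Y'\sim e^{-U}$. The entropies below are finite, because $H_n<\infty$, the second moments are finite, and $U$ grows at most quadratically.

\emph{Step 1: from $W$ to $S$.}
Fix such a coupling and condition on $X_n$. Apply Theorem~\ref{thm:fathi} to the conditional laws of $Y_n-X_n$ and $Y'-X_n$, and again to those of $Y_{n-1}-X_n$ and $Y'-X_n$. Since $Y_{n-1}-X_n=-(Y_n-X_n)$, the two inner products of means cancel when we add. Averaging over $X_n$ and using the joint convexity of $W_2^2$ gives
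\begin{equation}\label{WS}
W_{n-1}+W_n\le 2S_n+2k_n .
\end{equation}

\emph{Step 2: from $S$ to $W$.}
Take $Y':=Y_n+u_n$, and let $X$ be either $X_n$ or $X_{n+1}$. Since $Y'$ is a function of $Y_n$, we have $I(Y';X)\le I(Y_n;X)$. Hence \eqref{cost} gives
\[
K(Y'|X)\le K(Y_n|X)+W_n+\E\ip{u_n}{Y_n-X}+h(Y_n)-h(Y').
\]
Moreover, $h(Y_n)-h(Y')=-b_n-\E[U(Y_n+u_n)-U(Y_n)]$. Adding the inequalities for the two choices of $X$ and using (C2), we get
\begin{equation}\label{SW}
S_n+S_{n+1}\le 2W_n+k_n+k_{n+1}-2b_n+2(H_n-b_n)+2\iota .
\end{equation}

\emph{Step 3: summation.}
Let $\bar H:=H_0+n_0\iota$ and $E_n:=\bar H-\frac12(a_n+b_n)$. By (C1), $a_n,b_n\le H_n\le\bar H$. Combining \eqref{WS} at $n$ and $n+1$ with \eqref{SW},
\begin{align*}
W_{n+1}-2W_n+W_{n-1}&\le-4b_n+4(H_n-b_n)+4(k_n+k_{n+1})+4\iota\\
&\le-4(\bar H-\iota)+16E_n+8E_{n+1}.
\end{align*}
Multiply by $n_0-n$ and sum over $0\le n<n_0$. Since $W_{-1}=W_0$, the left side sums to $W_{n_0}-W_0\ge-W_0$. Therefore
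\[
24\,n_0\sum_{n=0}^{n_0}E_n\ge 2n_0(n_0+1)(\bar H-\iota)-W_0 .
\]
The theorem follows because $W_0\le\frac12W_2^2(\law X_0,\mu)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:PL}]
For any $x,z$, convexity and then smoothness give
\[
V(x)-\ip{\nabla V(x)}u+V(z+u)\ge2V(x)+\ip{\nabla V(x)}{z-x}\ge 2V\bigl(\tfrac{x+z}2\bigr)-\tfrac\eta4|x-z|^2 .
\]
With $q(x):=|x-y|^2/(2t)$, we have $q(x)+q(z)=2q(\frac{x+z}2)+|x-z|^2/(4t)$. Since $\eta\le1/t$, the Pr\'ekopa--Leindler inequality yields
\[
\int e^{-V+\ip{\nabla V}u-q}\cdot\int e^{-V(\cdot+u)-q}\le\Bigl(\int e^{-V-q}\Bigr)^2 .
\]
This rearranges to the claim.
\end{proof}

\section{A convex kick that does not create entropy}\label{sec:kick}

\subsection{Main result}

Let $Q$ be a probability measure from which we can sample. Let $F$ be an $\R^d$-valued map with $|F(z)-F(z')|\le\delta$ for all $z,z'$. We want to add the mean $\E_QF$ to a momentum $A\in\R^d$ using only $O(1)$ samples from $Q$.

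\begin{theorem}[Kick routine]\label{thm:kick}
On input $A$, the routine of \S\ref{ssec:routine} returns a vector $\bar F$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \textbf{Convex weights.} We have $\E[\bar F\mid A]=\int\omega_AF\,\D Q$, where $\frac12\le\omega_A\le\frac32$ and $\int\omega_A\,\D Q=1$. Moreover, $|\int\omega_A(z)\,\gamma(\D A)-1|\le\ngl$ uniformly in $z$.
\item \textbf{Non-positive work.} Suppose that $|\mathsf m-\E_QF|\le\ngl$, and set $A':=A+(\bar F-\mathsf m)/\sqrt2$. There are an event $\ok$ and a random variable $\psi$ such that, when $A\sim\gamma$,
\begin{equation}\label{dom}
\E[e^{-\psi};\,A'\in\cdot\,,\ \ok]\le\gamma(\cdot).
\end{equation}
For every fixed $A$ with $|A|\le6R$, and for $\theta:=c/\sqrt d$ with a universal $c\in(0,1]$,
\begin{equation}\label{work}
\Pr(\ok^{\mathsf c})\le\ngl,\qquad \E[e^{\theta\psi};\ok]\le1+\ngl .
\end{equation}
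On $\ok$, we have $|\bar F-F(z)|\le R$ for every $z$.
\end{enumerate}
\end{theorem}

\subsection{Construction}\label{ssec:routine}

Draw $\zeta\sim\gamma$. Split $A$ into the \emph{carrier} $\xi:=(A+\zeta)/\sqrt2$ and the \emph{probe} $\xi^\circ:=(A-\zeta)/\sqrt2$. Draw $Z_0\sim Q$. A \emph{residual} is a vector $r=F(Z)-F(Z_0)$ with a fresh $Z\sim Q$. Call it \emph{regular} if $|\ip{\xi^\circ}r|\le\frac1{16}$ and \emph{irregular} otherwise. Write $\hat r:=r\mathbf 1_{\rm regular}$ and $\check r:=r-\hat r$.

\begin{enumerate}
\item \textbf{Jumps.} Start from $S_0=0$. At each point $s$ of a rate-$2$ Poisson process on $[0,1]$, draw residuals $r,r'$ and an $\mathrm{Exp}(1)$ variable $E$. Add $E\hat r$ to $S$ with probability
\[
\tfrac12\bigl(1-\operatorname{clip}\ip{\xi+S_{s-}-s\hat r'}{\hat r}\bigr),
\]
where $\operatorname{clip}$ is the projection onto $[-\frac14,\frac14]$.
\item \textbf{Shear.} Draw one more residual $r$ and set $N:=(1-\frac14\operatorname{sign}\ip{\xi^\circ}r)\,\check r$.
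\item Return $\bar F:=F(Z_0)+S_1+N$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:kick}}

Given $(\xi^\circ,Z_0)$, let $\hat m:=\E\hat r$ and $\check m:=\E\check r$, and put $\xi_s:=\xi+S_s-s\hat m$. For a vector $r$, define the slab $I_r:=\{x:|\ip xr|\le\frac18\}$. We declare a failure in any of the following cases, and let $\ok$ be the event that none occurs.
\begin{itemize}
\item At a Poisson time with first residual $r$, the point $\xi_s$ is outside $I_{\hat r}$ just before or just after that time.
\item An auxiliary clock rings, whose rate is $\E_r[\,|\ip{\xi_s}{\hat r}|\,;\ \xi_s\notin I_{\hat r}]$.
\item $|\zeta|>R$, or $\sup_s|S_s|>\delta L$.
\end{itemize}
Failures are used only in the analysis. On $\ok$, we have $|\bar F-F(z)|\le\delta(L+3)\le R$.

\paragraph{Step 1: the jumps preserve the Gaussian.}
Condition on $(\xi^\circ,Z_0)$. The argument of the clip equals $\ip{\xi_{s-}}{\hat r}+s\ip{\hat m-\hat r'}{\hat r}$. The second term has mean zero over $r'$ and is at most $2\delta^2$ in absolute value, so no clipping occurs on $I_{\hat r}$. Consider the process $\xi_s$ killed at failures of the first two kinds. Its generator is the average over $r$ of the following dynamics:
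\begin{itemize}
\item drift with velocity $-\hat r$;
\item on $I_{\hat r}$, jump by $E\hat r$ at rate $1-\ip x{\hat r}$, and die upon landing outside $I_{\hat r}$;
\item off $I_{\hat r}$, die at rate $2+|\ip x{\hat r}|$.
\end{itemize}

Fix $v=\hat r$ and apply the forward operator of these dynamics to the density $\gamma$. The drift contributes $-\ip xv\gamma(x)$. Off $I_v$ there is no inflow, and the killing dominates the drift. On $I_v$ the outflow is $(1-\ip xv)\gamma(x)$. For the inflow, note that
\[
\int_0^\infty e^{-\tau}\bigl(1-\ip{x-\tau v}v\bigr)\gamma(x-\tau v)\,\D\tau=-\int_0^\infty\frac{\D}{\D\tau}\bigl[e^{-\tau}\gamma(x-\tau v)\bigr]\D\tau=\gamma(x).
\]
The actual inflow omits the sources $x-\tau v\notin I_v$. These satisfy $\ip{x-\tau v}v<-\frac18$, so the integrand is positive there. The inflow is therefore at most $\gamma(x)$, and the three contributions have a non-positive sum.

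Thus $\gamma$ is a supersolution of the forward equation. By iterating Duhamel's formula over the number of jumps, we conclude that if $\xi\sim\gamma$, then the law of $\xi_s$ on survival is at most $\gamma$. If $A\sim\gamma$, then $\xi$ and $\xi^\circ$ are independent standard Gaussians. Hence, given $Z_0$,
\begin{equation}\label{jumpdom}
\Pr\bigl((\xi_s,\xi^\circ)\in\cdot\,,\ \ok\bigr)\le\gamma\otimes\gamma\qquad\text{for all }s\in[0,1].
\end{equation}

\paragraph{Step 2: failures are rare.}
Fix $Z_0$ and $A$ with $|A|\le6R$. Call a residual \emph{exceptional} if $|\ip\zeta r|>\frac1{100}$, and let $\chi$ be the probability of this given $\zeta$. Since $r$ is independent of $\zeta$ and $|r|\le\delta$, we have $\E\chi\le2e^{-c/\delta^2}=\ngl$.

Failures of the third kind have negligible probability, because $\sup_s|S_s|/\delta$ is at most a compound Poisson variable with an exponential tail. Before such a failure, for $c_0$ small, every residual satisfies
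\begin{equation}\label{crude}
|\ip{\xi_s}r|\vee|\ip{\xi^\circ}r|\le C\delta R\le\sqrt d .
\end{equation}
Since $\xi-\xi^\circ=\sqrt2\,\zeta$, every non-exceptional residual also satisfies
\begin{equation}\label{close}
|\ip{\xi_s-\xi^\circ}r|\le\tfrac{\sqrt2}{100}+\delta^2(L+1)\le\tfrac1{32}.
\end{equation}
So a regular, non-exceptional $r$ has $|\ip{\xi_s}r|\le\frac3{32}$, and its jump leaves $I_r$ only if $E>1/(32\delta^2)$. The total rate of failures of the first two kinds is therefore at most $C\sqrt d\,\chi+2e^{-1/(32\delta^2)}$. This proves the first part of \eqref{work}.

\paragraph{Step 3: the shear dissipates.}
Let $\mathsf D:=N-\check m-(\mathsf m-\E_QF)$ and $\xi':=\xi_1+\mathsf D$. Then $\xi'=\xi+\bar F-\mathsf m$, so $A'=(\xi'+\xi^\circ)/\sqrt2$. Define
\[
\psi:=\tfrac12|\xi'|^2-\tfrac12|\xi_1|^2=\ip{\xi_1}{\mathsf D}+\tfrac12|\mathsf D|^2 .
\]
Given $(\xi^\circ,Z_0)$, the vector $\mathsf D$ is independent of $\xi_1$ and of $\ok$. Since $e^{-\psi}\gamma(\xi_1)=\gamma(\xi')$, the bound \eqref{jumpdom} implies \eqref{dom}.

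Now fix $|A|\le6R$, work on $\ok$, and take expectations over the last residual only. Put $\Gamma:=\E|\ip{\xi^\circ}{\check r}|$, so that $\Pr(r\text{ is irregular})\le16\Gamma$. If $r$ is irregular and non-exceptional, then \eqref{close} shows that $\ip{\xi_1}r/\ip{\xi^\circ}r\in[\frac12,\frac32]$. Together with \eqref{crude}, this gives
\begin{align*}
\ip{\xi_1}{\E N-\check m}&=-\tfrac14\E\bigl[\operatorname{sign}\ip{\xi^\circ}r\,\ip{\xi_1}{\check r}\bigr]\le-\tfrac18\Gamma+C\sqrt d\,\chi,\\
\E|N-\check m|^2&\le C\delta^2\Gamma,\\
\E\ip{\xi_1}{N-\check m}^2&\le C\sqrt d\,\Gamma+Cd\chi .
\end{align*}
Consequently $|\psi|\le C\sqrt d$ and
\[
\E\psi\le-\tfrac1{16}\Gamma+C\sqrt d\,\chi+\ngl,\qquad \E\psi^2\le C\sqrt d\,\Gamma+Cd\chi+\ngl .
\]
For $\theta=c/\sqrt d$ with $c$ small, the inequality $e^x\le1+x+x^2$ on $[-1,1]$ gives $\E e^{\theta\psi}\le1+C\chi+\ngl$. Averaging over the remaining randomness proves the second part of \eqref{work}.

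\paragraph{Step 4: the weights.}
By Campbell's formula,
\[
\E[\bar F\mid A]=\iint\bigl\{F(z_0)+\lambda_A(z_0,z)\,(F(z)-F(z_0))\bigr\}\,Q(\D z_0)\,Q(\D z).
\]
Here $\lambda_A(z_0,z)\in[\frac34,\frac54]$ is defined as follows. With $r:=F(z)-F(z_0)$, it is the expectation, given $A$ and $Z_0=z_0$, of
\[
1-\tfrac14\operatorname{sign}\ip{\xi^\circ}r\,\mathbf 1_{\rm irregular}-\int_0^1\operatorname{clip}\ip{\xi_s+s(\hat m-\hat r')}{\hat r}\,\D s .
\]
The representation in (i) thus holds with
\[
\omega_A(z):=1+\int[\lambda_A(z_0,z)-\lambda_A(z,z_0)]\,Q(\D z_0),
\]
which lies in $[\frac12,\frac32]$ and integrates to one.

Finally, let $A\sim\gamma$. By \eqref{jumpdom} and Step 2, the law of $(\xi_s,\xi^\circ)$ given $Z_0$ is within $\ngl$ of $\gamma\otimes\gamma$ in total variation. Under $\gamma\otimes\gamma$, irregularity and clipping have negligible probability and negligible effect, and the unclipped inner product has mean zero. Hence $|\int\lambda_A\,\gamma(\D A)-1|\le\ngl$ uniformly, which completes the proof of (i). \qed

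\section{Application to sampling}

\subsection{Main result}

\begin{theorem}[Cold-start ballistic acceleration]\label{thm:main}
Let $V\in C^2(\R^d)$ satisfy $0\prec\alpha I\preceq\nabla^2V\preceq\beta I$, and let $\kappa:=\beta/\alpha$. Given $\eps\in(0,1]$ and a point $x_0$ with $|\nabla V(x_0)|^2\le\alpha d$, there is an algorithm whose output law $\hat\pi$ satisfies $\KL(\hat\pi\|\pi)\le\eps^2$ and which, on every run, evaluates $\nabla V$ at most
\[
C\,\kappa^{1/2}d^{1/4}\log^{3/2}\frac{2\kappa d}\eps
\]
times. Here $C$ is a universal constant.
\end{theorem}

From an arbitrary point $x$, Nesterov's method finds a suitable $x_0$ with $O(\sqrt\kappa\log(2+\kappa|\nabla V(x)|^2/\alpha))$ further queries.

\subsection{The algorithm}

We use the parameters \eqref{param} and rescale space so that $\beta=\eta$ and $\alpha=\eta/\kappa$. At equilibrium, we consider the Markov chain $Z\to X^1\to X\to Y$, in which $Z\sim\pi$ and each arrow adds an independent standard Gaussian. In the notation of \S\ref{sec:decay}, $\mu=e^{-V_2}$, $U=V_3$, and $\bpi=\law(X,Y)$.

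To sample $X^1$ given $X=x$, we draw $Z\sim\pi^2_x$ and then a Gaussian bridge. Likewise, sampling $X$ given $Y=y$ reduces to a draw from $\pi^3_y$.

\paragraph{Half-turn.} From a state $(x,y)$, proceed as follows.
\begin{enumerate}
\item Draw $X^1$ given $X=x$, and draw $p\sim\cN(0,2I)$. Put $w:=X^1-y$ and $A:=\sqrt2\,(x-y-w/2)$.
\item Let $w_s$ solve $\ddot w_s=-w_s-2\nabla V_1(y+w_s)$ with $(w_0,\dot w_0)=(w,p)$. Define
\[
Q:=\int_0^\uppi\tfrac12\sin s\;\pi^1_{y+w_s}\,\D s .
\]
Let $F(z)$ be the projection of $4\nabla V(z)$ onto the ball of radius $\delta/2$ around $4\nabla V(y)$.
\item Run the kick routine on $A$ with this $Q$ and $F$. Return $x':=2y-x-\bar F/2$.
\end{enumerate}
The path $w_s$ is never computed. We only need samples from $Q$, which are provided in \S\ref{app:local}. A \emph{step} is a half-turn followed by the reflection $y\mapsto2x'-y$.

\paragraph{Epochs.}
Let $n_0:=\lceil\sqrt{\kappa/\eta+2}\,\rceil$. An \emph{epoch} starts from $X$, draws $Y\sim\cN(X,I)$, and runs a uniformly random number of steps in $\{0,\dots,n_0\}$. Then, with probability $1/2$, it resamples $X$ from $\bpi(\cdot\mid Y)$. The algorithm starts from $X\sim\cN(x_0,(\eta^{-1}+2)I)$ and runs $L$ epochs. It then draws $\hat Z\sim\pi^2_X$ and applies the post-processing of \S\ref{ssec:finish}.

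\paragraph{The ideal chain.}
Call $(x,y)$ \emph{good} if $|x-y|\le R$ and $|\nabla V(y)|\le R$. In the \emph{ideal chain}, all conditional draws are exact. A half-turn \emph{fails} if its input is not good, if $|w|\vee|p|>6R$, or if the kick routine fails. In that case the ideal chain draws $x'\sim\bpi(\cdot\mid y)$ instead. From now on, $\ok$ denotes the event that the half-turn does not fail.

\subsection{Analysis of the ideal chain}

\begin{lemma}[One half-turn]\label{lem:half}
There is a random variable $\psi$ such that, for $(X,Y)\sim\bpi$,
\[
\E[e^{-\psi};\,(X',Y)\in\cdot\,,\ \ok]\le\bpi(\cdot).
\]
For every good input, \eqref{work} holds, and a sample $Z\sim Q$ satisfies $F(Z)=4\nabla V(Z)$ except with negligible probability.
\end{lemma}

\begin{proof}
Take a good input. Concentration of $\pi^2_x$ shows that $|w|\vee|p|\le6R$ except with negligible probability. Assume this bound, which implies $|A|\le6R$. The map $\nabla V_1$ is $1$-Lipschitz and $|\nabla V_1(y)|\le2R$, so Gr\"onwall's inequality gives $\sup_{s\le\uppi}|w_s|\le CR$.

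Concentration of $\pi^1_{y+w_s}$ now shows that $|Z-y|\le C_0R/8$ except with negligible probability, provided $C_0$ is large. On this event $F(Z)=4\nabla V(Z)$. In particular, $\mathsf m:=4\E_Q\nabla V$ satisfies $|\mathsf m-\E_QF|\le\ngl$. Theorem~\ref{thm:kick}(ii) therefore supplies $\psi$ and \eqref{work}.

Duhamel's formula gives $w_\uppi=-w-\mathsf m$. With $A'$ as in Theorem~\ref{thm:kick}, this means that
\[
x=y+\tfrac12w+\tfrac1{\sqrt2}A,\qquad x'=y+\tfrac12w_\uppi-\tfrac1{\sqrt2}A'.
\]
At equilibrium and given $Y=y$, the vector $A$ is a standard Gaussian independent of $(w,p)$, and
\begin{equation}\label{inv}
\law(w,p)\propto\exp\bigl(-V_1(y+w)-\tfrac14|w|^2-\tfrac14|p|^2\bigr).
\end{equation}
The Hamiltonian flow $(w,p)\mapsto(w_s,\dot w_s)$ preserves \eqref{inv}. Applying \eqref{dom} conditionally on $(y,w,p)$ proves the first claim.
\end{proof}

Suppose the input has density $g$ with respect to $\bpi$. Let $g'$ be the density of the output restricted to $\ok$. By Lemma~\ref{lem:half}, each value of $g'$ is an integral of $ge^\psi$ against a sub-probability measure. Hence, for convex $\Phi$ with $\Phi(0)=0$, Jensen's inequality gives
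\begin{equation}\label{jensen}
\int\Phi(g')\,\D\bpi\le\E_{\bpi}\bigl[e^{-\psi}\,\Phi(ge^\psi);\ok\bigr].
\end{equation}

\begin{lemma}[The chain stays in the good set]\label{lem:good}
Fix any choice of the epoch lengths and the resampling coins. Except with negligible probability, every state of the ideal chain is good and no half-turn fails.
\end{lemma}

\begin{proof}
Let $\pi_0:=\cN(x_0,\eta^{-1}I)$. Smoothness and strong convexity at $x_0$ give
\[
\log\frac{\pi_0}\pi(z)\le\ip{\nabla V(x_0)}{z-x_0}+\frac d2\log(e\kappa).
\]
Therefore $\mathsf R_2(\pi_0\|\pi)\le\Delta:=d\log(e\kappa)$.

Let $g$ be the density, with respect to $\bpi$, of the current state restricted to the event that no failure has occurred. Initially $\int g^{1+\theta}\,\D\bpi\le e^{\theta\Delta}$ by data processing. Reflections and exact resampling do not increase this integral. By \eqref{jensen} and \eqref{work}, a half-turn multiplies it by at most $1+\ngl$. Thus it never exceeds $2e^{\theta\Delta}$.

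By \eqref{subg} and Gaussian concentration, $\bpi(\text{not good})\le e^{-cR^2}$. H\"older's inequality then gives
\[
\int_{\text{not good}}g\,\D\bpi\le2\exp\Bigl(\frac\theta{1+\theta}\,(\Delta-cR^2)\Bigr)\le2e^{-c'\sqrt d\,L}
\]
for $C_1$ large. We conclude by \eqref{work} and a union bound over the $O(Ln_0)$ states.
\end{proof}

\begin{lemma}[Verification of the two conditions]\label{lem:verify}
In every epoch, the ideal chain run for $n_0$ steps satisfies (C1) and (C2) with $\iota=\ngl$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:good}, each half-turn fails with probability $\rho\le\ngl$.

\emph{Condition (C1).}
Let $g$ be the input density. Let $g'$ and $g''$ be the densities of the output restricted to $\ok$ and to its complement. Apply \eqref{jensen} with $\Phi(t)=t\log t$ to $g'$. The same inequality, with $\psi=0$ and $\ok^{\mathsf c}$ in place of $\ok$, applies to $g''$, because exact resampling preserves $\bpi$. Adding the two bounds,
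\[
\int g'\log g'\,\D\bpi+\int g''\log g''\,\D\bpi\le H_n+\E[\psi;\ok].
\]
By \eqref{work}, $\E[\psi;\ok]\le\theta^{-1}\E[e^{\theta\psi}-1;\ok]\le\ngl$. By convexity of the KL divergence, the entropy of $g'+g''$ exceeds the left side by at most the binary entropy of $\rho$, which is negligible. The reflection preserves $\bpi$, so (C1) follows.

\emph{Condition (C2).}
Write $Y=Y_n$, $u=u_n$, and $\Omega=(Y,w,p)$. The quantities $Q$, $\bar F$, and $\omega_A$ are defined for every input, good or not. We have $f_n=\bar F/4$ unless the half-turn fails. Also, $F(Z)=4\nabla V(Z)$ for $Z\sim Q$ except with negligible probability. By Lemma~\ref{lem:moments} and H\"older's inequality, these two exceptions contribute negligibly. Theorem~\ref{thm:kick}(i) therefore gives
\[
\E\ip{f_n}u\le\E\int\bar\omega\,\ip{\nabla V}u\,\D Q+\ngl,\qquad \bar\omega:=\E[\omega_A\mid\Omega].
\]
Since $\bar\omega Q$ is a probability measure, \eqref{gibbs} bounds the inner integral by
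\begin{equation}\label{two}
\log\E_Qe^{\ip{\nabla V}u}+\E_Q(\bar\omega-1)^2 .
\end{equation}

The variables $(X^1,p)$ are drawn from their equilibrium conditional law. So the chain rule gives $H_n-b_n=\ell_1+\ell_2$. Here $\ell_1$ is the expected KL divergence of $\law(w,p\mid Y)$ from \eqref{inv}, and $\ell_2:=\E\,\KL(\law(A\mid\Omega)\|\gamma)$.

By Theorem~\ref{thm:kick}(i), $|\bar\omega-1|\le\TV(\law(A\mid\Omega),\gamma)+\ngl$. By Pinsker's inequality, the second term of \eqref{two} thus has expectation at most $\ell_2+\ngl$.

For the first term, note that if $(w,p)$ has the law \eqref{inv}, then $y+w_s$ has the conditional law of $X^1$ given $Y=y$, for every $s$. The average of $Q$ is then $\pi^3_y$. Apply \eqref{gibbs} conditionally on $Y$, followed by Lemma~\ref{lem:PL}:
\[
\E\log\E_Qe^{\ip{\nabla V}u}\le\ell_1+\E\log\E_{\pi^3_Y}e^{\ip{\nabla V}u}\le\ell_1+\E[U(Y+u)-U(Y)].
\]
Adding the two bounds proves (C2).
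\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{ssec:finish}

\paragraph{Convergence.}
By convexity and data processing, the value of $\KL(\law X\|\mu)$ at the end of an epoch is at most the average bounded in Theorem~\ref{thm:decay}. Talagrand's inequality for $\mu$ gives $W_2^2(\law X_0,\mu)\le2n_0^2H_0$. By Lemma~\ref{lem:verify}, an epoch therefore takes the divergence $H_0$ to at most $\frac{23}{24}H_0+\ngl$. The initial divergence is at most $\Delta$, so after $L$ epochs it is negligible. Hence the ideal $\hat Z$ is within $\ngl$ of $\pi$ in total variation.

\paragraph{Implementation.}
The actual algorithm performs all conditional draws with the sampler of \S\ref{app:local}. It stops and sets $\hat Z:=x_0$ if it meets a state that is not good, if $|w|\vee|p|>6R$, or if it exhausts a budget of $CLn_0$ queries.

By Lemma~\ref{lem:impl}, each draw has negligible error, and its query count has a uniformly bounded exponential moment given the past. A half-turn makes $3+2J$ draws with $J\sim\operatorname{Poisson}(2)$. By Chernoff's bound, for $C$ large the budget is exhausted with probability at most $e^{-L}$. Together with Lemma~\ref{lem:good}, this couples the actual and ideal chains so that they agree except with negligible probability. Thus $\TV(\law\hat Z,\pi)\le\ngl$, and the number of queries is at most $CLn_0=O(\kappa^{1/2}d^{1/4}L^{3/2})$.

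\paragraph{From total variation to KL.}
Project $\hat Z$ onto the ball of radius $3R/\sqrt\alpha$ around $x_0$, and call the resulting law $\nu$. The mode of $\pi$ is within $\sqrt{d/\alpha}$ of $x_0$, so concentration of $\pi$ gives $W_2^2(\nu,\pi)\le\ngl$. The algorithm outputs a sample from $\hat\pi:=\nu*\cN(0,\tau I)$, where $\tau:=\eps^2/(4d)$.

Let $\tilde\pi:=\pi*\cN(0,\tau I)$. Joint convexity gives $\KL(\hat\pi\|\tilde\pi)\le W_2^2(\nu,\pi)/(2\tau)\le\ngl$. For independent $v,v'\sim\cN(0,\tau I)$, convexity of $V$ and \eqref{subg} give
\[
e^{\mathsf R_2(\tilde\pi\|\pi)}=\E\,\E_{Z\sim\pi}\,e^{2V(Z)-V(Z-v)-V(Z-v')}\le\E e^{\eta|v+v'|^2/2}=(1-2\eta\tau)^{-d/2}\le e^{\eps^2/2}.
\]
By \eqref{triangle}, $\KL(\hat\pi\|\pi)\le\eps^2/2+\ngl\le\eps^2$. \qed

\subsection{Beyond strong log-concavity}

\begin{corollary}\label{cor}
Let $0\preceq\nabla^2V\preceq\beta I$ and $\eps\in(0,1]$, and suppose we are given a sample from $\pi_0$. In (i) and (ii), let $\kappa:=\beta/\alpha\ge1$. The following expected numbers of gradient evaluations suffice.
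\begin{enumerate}[label=(\roman*)]
\item If $\pi$ satisfies a Poincar\'e inequality with constant $1/\alpha$, then $\Ot(\kappa^{1/2}d^{1/4}\,(\mathsf R_2(\pi_0\|\pi)+\log(2/\eps)))$ evaluations give KL error $\eps^2$.
\item If $\pi$ satisfies a log-Sobolev inequality with constant $1/\alpha$, then $\Ot(\kappa^{1/2}d^{1/4})$ evaluations give KL error $\eps^2$.
\item If $W_2(\pi_0,\pi)\le W$, then $\Ot((1+\beta^{1/2}W/\eps)\,d^{1/4})$ evaluations give total variation error $\eps$.
\end{enumerate}
Here $\Ot$ hides polylogarithmic factors in $d$ and $1/\eps$, in $\kappa$ and a known bound on $\mathsf R_2(\pi_0\|\pi)$ for (i) and (ii), and in $\beta W^2$ for (iii).
\end{corollary}

\begin{proof}
The proximal sampler with step size $t$ alternates $Y\sim\cN(X,tI)$ and $X\sim\pi^t_Y$. By \cite{CCSW22}, one iteration multiplies $\chi^2$ by at most $(1+\alpha t)^{-2}$ in case (i). It multiplies $\mathsf R_2$ by at most $(1+\alpha t)^{-1}$ in case (ii). In case (iii), one iteration reaches KL error $W^2/t$.

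Take $t=1/\alpha$ in (i) and (ii), and $t=\beta^{-1}+W^2/\eps^2$ in (iii). Let $k$ be the number of iterations needed. The law $\pi^t_y$ has condition number at most $1+\beta t$. We sample it by Theorem~\ref{thm:main} with KL error $\eps^2/(8k)$, after finding the starting point with Nesterov's method. By the chain rule, every iterate is within KL divergence $\eps^2/8$ of the corresponding exact iterate. We conclude by \eqref{triangle} in (i) and (ii), and by Pinsker's inequality in (iii).

It remains to bound the cost of the starting points, which depends logarithmically on $|\nabla V(Y)|$. In (i) and (ii), \eqref{gibbs}, \eqref{triangle}, and \eqref{subg} give $\E|\nabla V(X)|^2\le C\beta(d+\mathsf R_2(\pi_0\|\pi))$ at every iterate. In (iii), $\E|\nabla V(X)|^2\le2\beta d+2\beta^2W^2$. Since $|\nabla V(Y)|\le|\nabla V(X)|+\beta|Y-X|$, Jensen's inequality bounds the expected cost.
\end{proof}

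\appendix
\section{Deferred proofs for the sampling algorithm}

\subsection{The local sampler}\label{app:local}

The next lemma is first-order rejection sampling \cite{CCDR26}, with a center that is known only through unbiased estimates.

\begin{lemma}[Rejection sampling with a random center]\label{lem:fors}
Let $|\nabla V(y)|\le R$, $t\in\{1,2,3\}$, and $|a-y|\le CR$. Suppose we can draw i.i.d.\ copies of a vector $B$ with $|B|\le\delta$. Then we can sample from $\pi^t_{a+\E B}$ up to negligible total variation error. The number of copies used, and the number of queries besides $\nabla V(y)$, are each at most a random variable $J^*$. This variable has a fixed law with mean less than $1/3$ and an exponential tail, and it is independent of the copies.
\end{lemma}

\begin{proof}
Substitute $z(G):=a-t\nabla V(y)+\sqrt t\,G$. The target law of $G$ is proportional to
\[
\gamma(G)\exp\bigl(-P(G)+\ip G{\E B}/\sqrt t\bigr),\qquad P(G):=V(z(G))-\sqrt t\,\ip{\nabla V(y)}G .
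\]
Note that $|\nabla P(G)|\le C\eta(R+|G|)$. Let $G'\sim\gamma$, let $s$ be uniform on $[0,\uppi/2]$, and put $G_s:=G\cos s+G'\sin s$. Define
\[
\Xi:=\tfrac\uppi2\ip{\nabla P(G_s)}{\dot G_s}+\ip GB/\sqrt t .
\]
Then $\varphi(G):=\E[\Xi\mid G]$ equals the exponent above, up to an additive constant.

Let $\bar\Xi$ be $\Xi$ clipped to $[-\frac18,\frac18]$, and let $\bar\varphi(G):=\E[\bar\Xi\mid G]$. Propose $G\sim\gamma$, draw $J\sim\operatorname{Poisson}(1/4)$, and accept with probability $\prod_{j\le J}(\frac12+4\bar\Xi_j)$, using conditionally independent copies. Repeat until acceptance. The acceptance probability given $G$ is $e^{\bar\varphi(G)-1/8}$, so the output law is proportional to $\gamma e^{\bar\varphi}$.

A round with $J=0$ always accepts. We may therefore take $J^*$ to be the sum of the $J$'s up to the first zero. It has mean $\frac14e^{1/4}<\frac13$ and an exponential tail.

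When $G\sim\gamma$, the vectors $G_s$ and $\dot G_s$ are independent standard Gaussians, and $G$ is independent of $B$. Gaussian integration and Cauchy--Schwarz give $\E e^{\pm16L\Xi}\le e^{CL^2\delta^2}\le e^L$ for $c_0$ small. By Jensen's inequality,
\[
\E_\gamma|e^\varphi-e^{\bar\varphi}|\le e^{1/8}\,\E\bigl[e^{(|\Xi|-1/8)_+}-1\bigr]\le e^{1/8}\,\E e^{16L(|\Xi|-1/8)}\le Ce^{-L}.
\]
Since $\E_\gamma e^{\bar\varphi}\ge e^{-1/8}$, the claim follows.
\end{proof}

\begin{lemma}[Implementation of the conditional draws]\label{lem:impl}
At a good state $(x,y)$, we can sample from $\pi^2_x$ and $\pi^3_y$. If also $|w|\vee|p|\le6R$, we can sample from $Q$. Each draw has negligible total variation error, and its query count has a uniformly bounded exponential moment.
\end{lemma}

\begin{proof}
For the first two laws, use Lemma~\ref{lem:fors} with $B=0$. For $Q$, it suffices to sample from $\pi^1_{y+w_s}$ for any given $s\in[0,\uppi]$. By Duhamel's formula,
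\[
y+w_s=a_s-2\int_0^s\sin(s-s')\,\bigl[\nabla V_1(y+w_{s'})-\nabla V(y)\bigr]\,\D s',
\]
where $a_s:=y+w\cos s+p\sin s-2(1-\cos s)\nabla V(y)$ is explicit.

Apply Lemma~\ref{lem:fors} with $a=a_s$ and the following $B$. Draw $s'\in[0,s]$ with density proportional to $\sin(s-s')$. Call the sampler recursively at time $s'$ to obtain $Z'$, and set
\[
B:=-\tfrac12(1-\cos s)\,\bigl(F(Z')-4\nabla V(y)\bigr).
\]
Then $|B|\le\delta/2$. The recursion is dominated by a subcritical Galton--Watson tree whose offspring law is that of $J^*$. Hence it terminates, and its total size has an exponential moment.

Let $\mathsf e$ be the supremum over $s$ of the total variation error of the recursive sampler. The bound on the truncation in the proof of Lemma~\ref{lem:half} holds at each time $s'$, so $|a_s+\E B-(y+w_s)|\le\delta\mathsf e+\ngl$. The laws $\pi^1_a$ form an exponential family with covariance at most $I$. Hence $\KL(\pi^1_a\|\pi^1_{a'})\le\frac12|a-a'|^2$, and $\TV(\pi^1_a,\pi^1_{a'})\le|a-a'|$. It follows that $\mathsf e\le\delta\mathsf e+\ngl$, so $\mathsf e$ is negligible.
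\end{proof}

\subsection{Moment bounds}

\begin{lemma}[Polynomial moments]\label{lem:moments}
Along the ideal chain, $\|u_n\|_{L^2}$ is at most $(ML)^C$. The same bound holds for the $L^4$ norms of $f_n$, of $\bar F$, and of $\nabla V(Z)$ with $Z\sim Q$.
\end{lemma}

\begin{proof}
Let $y^*$ be the minimizer of $U$. Both $y^*$ and $x_0$ are within $(ML)^C$ of the common mean of $\pi$ and $e^{-U}$. Hence the initial state is within $(ML)^C$ of $(y^*,y^*)$ in $L^4$.

A successful step moves $Y$ by at most $CR$. A draw from $\bpi(\cdot\mid y)$ has mean $y-\nabla U(y)$ and centered $L^4$ norm at most $C\sqrt d$. Since $0\preceq\nabla^2U\preceq I/3$, the maps $y\mapsto y-\nabla U(y)$ and $y\mapsto y-2\nabla U(y)$ are nonexpansive, and they fix $y^*$. Also, $X_n=(Y_n+Y_{n-1})/2$.

Thus every step, and every restart of an epoch, increases the running maximum of $\|Y_n-y^*\|_{L^4}$ by at most $CR$. This bounds $X_n-y^*$ and $Y_n-y^*$ in $L^4$, and hence bounds $u_n$ and $f_n$. The remaining bounds follow from the Lipschitz continuity of $\nabla V$, Gr\"onwall's inequality for $w_s$, and the concentration of the laws $\pi^t_a$.
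\end{proof}

\end{document}
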